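\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\theoremstyle{remark}
\newtheorem{Example}{Example}
\newtheorem*{Remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Siu's Rigidity Theorem in the singular case]{Piecewise Euclidean Structures on Ball Quotients\\ and Siu's Rigidity Theorem in the Singular Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed complex hyperbolic manifold of complex dimension $n\ge2$. We prove that every closed nonpositively curved piecewise Euclidean manifold with the same fundamental group is, after an affine change of the metric on its cells, polyhedral K\"ahler and biholomorphic to $M$. Nothing is assumed about its singularities. If they are modelled on hyperplane arrangements, then the singular set is totally geodesic in $M$ and $n\le6$.
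\end{abstract}

\maketitle

\section*{Introduction}

Suppose that $M$ is a closed Riemannian manifold of nonpositive curvature. Davis, Okun and Zheng \cite[Question A]{DOZ} asked whether $M$ also carries a piecewise Euclidean metric which is nonpositively curved in Aleksandrov's sense. A real hyperbolic manifold carries many, since each net in it produces one \cite{CDM}. An irreducible locally symmetric manifold of higher rank carries none, because the rigidity theorems of Eberlein and Gromov remain true for singular metrics \cite{DOZ,Le}.

For complex hyperbolic manifolds a negative answer was expected in \cite{DOZ}. The problem is also raised in \cite[7.A.IV]{G} and \cite[7.3]{DM}. Panov \cite{P2} then found an example in complex dimension two. His metric is of a very special kind: it is \emph{polyhedral K\"ahler}, so that its holonomy is unitary and its singular set is a complex curve.

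In this paper we show that there is no other kind. Let $M$ be a closed complex hyperbolic manifold of complex dimension $n\ge2$, and let $V$ be any closed nonpositively curved piecewise Euclidean manifold with the same fundamental group. The Rigidity Theorem (Theorem A in Section 2) asserts that $V$ has a parallel complex structure for which it is biholomorphic to $M$, and that its singular set is a divisor which, weighted by the angle excesses, represents the canonical class. Thus a singular rigidity theorem does hold in rank one, provided that the metric is polyhedral. It turns Question A for these manifolds into a question about divisors on a projective variety.

In Section 3 we apply this to metrics whose singularities are, like Panov's, modelled on hyperplane arrangements. We show that these exist only if $n\le6$ and $M$ contains closed totally geodesic complex hypersurfaces (Theorem B). We do not decide existence when other complex singularities are allowed.

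Next we comment on the proof. As in Siu's theorem \cite{S2}, we start with a harmonic map $u\colon M\to V$. The Bochner formula of Siu and Sampson \cite{Sa} was extended to buildings and similar complexes in \cite{GS,DMV}, by a regularity theory which does not apply here. (Cubical metrics are excluded in \cite{DP}, using hyperplanes.) In Section 2.1 we obtain the formula from a theorem of De Philippis and Rindler \cite{DR} instead, and conclude that $u$ is pluriharmonic.

At this stage Siu uses the negative curvature of the target to see that $u$ is holomorphic. Our target is flat almost everywhere and has no complex structure to begin with, so this step must be replaced. We do so in three stages. In Section 2.2 the topology of a Stein manifold shows that the fibers of $u$ are acyclic. This is an analogue of the theorem of Schoen and Yau \cite{SY} on surfaces; see \cite{KZ} for related results on domains in $\C^n$. In Section 2.4 the absence of folds forces a Monge--Amp\`ere mass to vanish. It follows that $u$ is either holomorphic or locally a product of harmonic maps of surfaces. The argument with flat leaves used there is in the spirit of \cite{WZ}. In Section 2.5 we show that the second alternative would produce an infinitesimal deformation of $M$, which is impossible by \cite{CV}.

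\section{Piecewise Euclidean and polyhedral K\"ahler structures}

\subsection{Strata and holonomy}
Let $V$ be a closed connected topological $2n$--manifold with a finite piecewise Euclidean cell structure. Suppose that its metric $g$ is nonpositively curved, so that the universal cover $X$ is CAT(0). We refer to \cite{BH} for the basic facts about such spaces.

A small ball about a point $p$ is isometric to a ball about the vertex of the tangent cone $T_p=\R^k\times C_p$, where $C_p$ has no Euclidean factor. The factors $\R^k$ fit together into finitely many connected flat \emph{strata} of $V$. The open stratum is the regular set $V_{\rm reg}$. It meets each small ball in a connected set, and there are no strata of codimension one. Strata of codimension two will be called \emph{ridges}. Along a ridge, $C_p$ is a cone of angle $2\pi\beta>2\pi$, the \emph{cone angle}. Strata of higher codimension will be called \emph{deep}. Every singular point lies in the closure of a ridge, since a CAT(1) spherical space form of dimension at least two is a round sphere.

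The universal cover of $V_{\rm reg}$ develops into $E=\R^{2n}$. By \emph{holonomy} we mean the linear holonomy. A stratum $S$, approached from a given sheet, develops into an affine subspace. We denote its conormal space by $N_S\subset E^*$. If $S$ lies in the closure of $S'$, then $N_{S'}\subset N_S$ for corresponding sheets. Let $\cN$ be the countable set of conormal planes of ridges, taken over all sheets.

\begin{Lemma}\label{flat}
{\rm(a)} If $X$ contains no flat plane, then there is no plane $\Pi\subset E$ on which every $N\in\cN$ has rank at most one.

{\rm(b)} If $p\in S$, then $N_S$ is spanned by the conormal planes of the ridges of $T_p$, taken over all sheets.

{\rm(c)} If $T_p$ contains a flat plane through the vertex whose other points are regular, then $p$ is regular.
\end{Lemma}

\begin{proof}
(a) Almost every translate of $\Pi$ misses all the developed ridges. So it lifts to a flat plane in $X$.

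(b) Let $e$ be a nonzero vector annihilated by all these planes. As in (a), almost every plane containing the direction $e$ lifts to a flat in $T_p$. Hence almost all lines in the direction $e$ lift to mutually parallel geodesics. Their parallel set is $T_p$, so $e$ is tangent to the Euclidean factor.

(c) Fix a line $\ell$ through the vertex in the given plane. Each other parallel line in the plane stays a positive distance from the singular set, so it is interior to the parallel set $\R\times Y$ of $\ell$. By convexity, $\R\times Y$ contains a Euclidean $2n$--ball centered at a point of $\ell$. Translating along $\ell$ gives such a ball centered at the vertex. It is open by invariance of domain.
\end{proof}

\subsection{Polyhedral K\"ahler metrics}
Suppose that $J$ is a parallel complex structure on $V_{\rm reg}$, not necessarily orthogonal, for which all strata are complex. Then $g_J=\frac12(g+g(J\cdot,J\cdot))$ is piecewise Euclidean, with the same cells, affine structure and cone angles as $g$. It is polyhedral K\"ahler in the sense of \cite{P1}.

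\begin{Example}[\cite{P2}]
Certain orbifold structures on $\mathbb{CP}^2$, branched over line arrangements, carry nonpositively curved polyhedral K\"ahler metrics. One of them is a compact quotient of the ball. Its finite manifold covers satisfy the hypotheses of both our theorems.
\end{Example}

\begin{Example}[\cite{K}]\label{slit}
A harmonic homotopy equivalence from a Riemann surface to a flat cone surface can collapse arcs to cone points. So we may not assume that $u$ is injective, or that the preimage of the singular set has codimension two.
\end{Example}

\section{Siu's Rigidity Theorem in the singular case}

The following assumptions are in force throughout this section.

\emph{Let $(M,\omega)$ be a closed K\"ahler manifold of negative sectional curvature and complex dimension $n\ge2$, with $H^1(M,T_M)=0$. Let $(V,g)$ be a closed nonpositively curved piecewise Euclidean manifold, and fix an isomorphism $\Gamma=\pi_1M\cong\pi_1V$.}

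Complex hyperbolic manifolds satisfy the assumptions on $M$, by \cite{CV}. Both manifolds are aspherical, so $\dim V=2n$. Since $\Gamma$ is word hyperbolic, $X$ contains no flat plane.

\begin{TA}
The isomorphism is induced by a homeomorphism $u\colon M\to V$ with the following properties.

{\rm(1)} There is a parallel complex structure $J$ on $V_{\rm reg}$ for which all strata are complex and $u$ is biholomorphic over $V_{\rm reg}$.

{\rm(2)} The preimage of the singular set is a complex hypersurface. If its components $D_j$ have cone angles $2\pi\beta_j$, then
$$c_1(K_M)=\sum_j(\beta_j-1)[D_j].$$

Thus $g_J$ is a polyhedral K\"ahler metric on $M$. If no cone angle is a multiple of $\pi$, then $g_J=g$.
\end{TA}

We take for $u$ an energy minimizer in the given homotopy class. It exists and is Lipschitz \cite{GS,KS}. We also write $u$ for the lift $\widetilde M\to X$. On the preimage $\Omega$ of a small ball about $p$ we write
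$$u=(u',v)\colon\Omega\to\R^k\times C_p,\qquad Z=v^{-1}(\text{vertex}).$$

\subsection{Pluriharmonicity}

\begin{Prop}\label{ph}
The restriction of $u$ to every embedded holomorphic disc is harmonic.
\end{Prop}

\begin{proof}
First let $w$ be a harmonic map from a domain in flat $\C^n$ to $X$. Let $\gamma$ be its pullback tensor and $e=\tr\gamma$. We use the following facts from \cite{GS,KS}: $w$ is locally Lipschitz; $\Delta d^2(w,q)\ge2e$ for each $q\in X$; $\operatorname{div}\gamma=\frac12de$; and the distance between two harmonic maps is subharmonic. In particular $\gamma(a,a)^{1/2}$ is subharmonic for each constant vector $a$. Define distributions
\begin{gather*}
R_{ijkl}=\partial_j\partial_k\gamma_{il}+\partial_i\partial_l\gamma_{jk}-\partial_i\partial_k\gamma_{jl}-\partial_j\partial_l\gamma_{ik},\\
\cB(w)=-\sum_{\alpha,\beta}R(\partial_\alpha,\partial_\beta,\bar\partial_\alpha,\bar\partial_\beta).
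\end{gather*}
If $\omega_w$ is the $(1,1)$--form associated with $\gamma$, then $\cB(w)$ is a constant multiple of $i\partial\bar\partial\omega_w\wedge\omega^{n-2}$. For a Euclidean target, $\cB(w)=2\sum|w_{\alpha\bar\beta}|^2$.

\emph{Step 1: $R$ is a measure.} Put
$$D_a(x)=d^2(w(x-a),w(x+a)),\qquad L_a(x)=2\int_{-1}^1\gamma_{x+ta}(a,a)\,dt,$$
so that $D_a\le L_a$ almost everywhere. Average over $|a|=r$ and integrate against a nonnegative test function. Then $L_a$ gives $2r^2e/n+O(r^4)$. The mean value formula and $\Delta d^2(w,q)\ge2e$ give the same expression as a lower bound for $D_a$. (Moving the base point from $x-a$ to $x$ costs $O(r^4)$, by the symmetry $a\mapsto-a$.) Hence $\epsilon^{-4}(L_{\epsilon a}-D_{\epsilon a})$ is bounded in $L^1_{\rm loc}$ as a function of $(x,a)$.

Consider the parallelogram with vertices $x\pm\epsilon a\pm\epsilon b$. Add the quantities $L$ for its four sides, subtract those for its two diagonals, and divide by $\epsilon^4$. By Taylor's formula the result tends to $-\frac83R(a,b,a,b)$ as a distribution. The same combination of the quantities $D$ is nonnegative, because $X$ is CAT(0). So for each bump function $\phi\ge0$, the distribution $\int\phi(a,b)R(a,b,a,b)\,da\,db$ is bounded above by a measure, and hence is a measure. These integrals span the components of $R$.

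\emph{Step 2: $\cB(w)\ge0$.} The theorem of \cite{DR} says that if a vector measure satisfies a homogeneous system with constant coefficients, then the direction of its singular part lies almost everywhere in the kernel of the symbol at some covector $\xi\ne0$. Apply it to the identity $\partial_{[m}R_{ij]kl}=0$. The direction $R^0$ of the singular part satisfies $R^0(a,b,\cdot,\cdot)=0$ for $a,b\perp\xi$. So it is determined by the form $-R^0(\xi,\cdot,\xi,\cdot)$ on $\xi^\perp$. This form is nonnegative, since $\sum_iR_{ijil}=-\Delta\gamma_{jl}$ is nonpositive. Thus $R^0=-\sum_k(\xi\wedge\eta_k)^{\otimes2}$, and its contribution to $\cB$ is $\sum|(\xi\wedge\eta_k)(\partial_\alpha,\partial_\beta)|^2\ge0$.

Almost every $x$ is a density point of the preimage of a stratum. Write $w=(w',v)$ near $x$. The subharmonic function $|v|$ vanishes on a set of density one, so its supremum on $B_r(x)$ is $o(1)$ times its supremum on $B_{2r}(x)$. Hence $|v|$ and the energy of $v$ vanish to infinite order at $x$. The density of $\cB(w)$ is therefore $2\sum|w'_{\alpha\bar\beta}|^2\ge0$.

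\emph{Step 3: the formula on $M$.} Define $\cB(u)$ as the same multiple of $i\partial\bar\partial\omega_u\wedge\omega^{n-2}$. Its total integral is zero. In holomorphic normal coordinates at $x$, the metric is Euclidean up to $O(r^2)$ on $B_{2r}$. Let $w$ be the map on $B_{2r}$ which is harmonic for the Euclidean metric and has the boundary values of $u$. Put $I=\int_{B_{2r}}|\gamma_u-\gamma_w|$, and let $\mathcal E$ be the Euclidean energy. Comparing $w$ with the midpoint map of $u$ and $w$, and then using the minimality of $u$, we get
$$I^2\le Cr^{2n}(\mathcal E(u)-\mathcal E(w))\le C'r^{2n+2}I.$$
So $I=O(r^{2n+2})$. If $\eta_r$ is a standard bump of mass one on $B_r$, it follows that
$$\langle\cB(u),\eta_r\rangle=\langle\cB(w),\eta_r\rangle+O(1)\ge-C,$$
uniformly in $x$ and $r$. Hence $\cB(u)$ is a measure with nonnegative singular part. Its density is computed as in Step 2. Since the total mass is zero, $\partial\bar\partial u'=0$ almost everywhere on the preimage of each stratum.

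The subharmonicity of $\gamma_w(a,a)^{1/2}$ gives $|\nabla\gamma_w|^2\le C\Delta e_w$ on $B_r$. By the estimate for $I$, we get $|\langle\nabla\gamma_u,\eta_r\rangle|^2\le C\langle\Delta e_u,\eta_r\rangle+C$. Integrating over the center $x$ and letting $r\to0$ shows that $\gamma_u\in W^{1,2}$. On the preimage of a stratum we have $\gamma_u=\gamma_{u'}$, and hence $\nabla\gamma_u=\nabla\gamma_{u'}$, almost everywhere. Therefore $d\omega_u=0$.

\emph{Step 4: changing the metric.} The energy of $u$ is a multiple of $\int\omega_u\wedge\omega^{n-1}$, so it is the same for all K\"ahler metrics in the class $[\omega]$. This applies equally to a minimizer for any other metric in the class. Hence $u$ minimizes for all of them.

Given a chart and a constant Hermitian metric on it, a regularized maximum of potentials gives a metric in $[\omega]$ which is proportional to the given one near any chosen point. So $u$ is harmonic in the chart for every constant Hermitian metric. Letting the metric degenerate, we see that $u$ minimizes the energy in the $z_1$--direction alone. Now replace $u$ on each $z_1$--disc by the harmonic map with the same boundary values, and interpolate with $u$ by a cutoff function of the other variables. This is a competitor, since the replacement is Lipschitz in those variables by the maximum principle. So $u$ is harmonic on almost every such disc, and by continuity on every one.
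\end{proof}

In particular $u'$ is pluriharmonic, and $d(u(x),u(y))$ is plurisubharmonic (psh) both in $(x,y)$ and in $(x,\bar y)$.

Call a set \emph{thin} if it is a countable union of locally pluripolar sets and sets of finite $(2n-2)$--dimensional Hausdorff measure. A thin set is polar, has zero $(2n-1)$--measure, and meets almost every complex line in a given direction in a polar set. A closed thin set does not locally disconnect. It is removable for bounded holomorphic functions and for psh functions which are bounded above.

\begin{Lemma}\label{cone}
Let $w$ be a Lipschitz map from a domain in $\C^n$ to a proper CAT(0) cone, harmonic on embedded holomorphic discs. Let $Z$ be the preimage of the vertex. The averages of the pullback tensor over small balls about any $x$ converge to a form $\gamma_x$. Let $h_x$ be its Hermitian part.

{\rm(a)} The logarithms of the Gram determinants of $h$ are psh, or identically $-\infty$. So $h$ has constant rank $r$ off a pluripolar set, and $Z$ has measure zero unless $w$ is constant.

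{\rm(b)} The $(2,0)$--part of $\gamma$ is holomorphic.

{\rm(c)} If $x\in Z$, every limit of $w(x+t\xi)/t$ as $t\to0$ is a linear map onto a flat, with pullback metric $\gamma_x$.

{\rm(d)} If $r\ge2$, then $Z$ is thin.
\end{Lemma}

\begin{proof}
For a holomorphic vector field $s$, the function $d^2(w(y),w(y+ts(y)))/t^2$ is psh. So $\gamma(s,s)$ is psh, with $s$ regarded as a real vector field, and the averages converge. The convolutions of $h$, plus small multiples of the identity, are smooth metrics of seminegative Griffiths curvature which decrease to $h$. This gives (a). For (b), the Hopf differential is holomorphic on each complex line, and we polarize.

Let $w_*$ be a limit as in (c). The function $y\mapsto d(w_*(y),w_*(y+\xi))$ is psh and bounded on $\C^n$, so it is a constant $\rho(\xi)$. Since $\rho(y-y')$ is psh in $(y,\bar y')$, the function $\rho$ is convex. Being also subadditive and even, it is a seminorm, and it is Euclidean since the target is CAT(0). Upper semicontinuity gives $\rho^2\le\gamma_x$. Radial variations give $\Delta|w|^2=2|dw|^2$ on each complex line, and in the limit $\rho(\xi)^2+\rho(i\xi)^2=\gamma_x(\xi,\xi)+\gamma_x(i\xi,i\xi)$. Hence $\rho^2=\gamma_x$.

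In (d), the set where $h$ has rank less than two is pluripolar. At any other point of $Z$, the tangent cone of $Z$ lies in a subspace of codimension two, by (c). Such points form a countably $(2n-2)$--rectifiable set \cite[3.3.5]{F}.
\end{proof}

\subsection{The fibers of the harmonic map}

Put $U=u^{-1}(V_{\rm reg})$ and $\Sigma=M-U$.

\begin{Prop}\label{acyclic}
The fibers of $u$ have the mod $2$ \v Cech cohomology of a point, and $u\colon U\to V_{\rm reg}$ is a homeomorphism.
\end{Prop}

\begin{proof}
Let $W$ be the quotient by $\Gamma$ of the product of $\widetilde M$ with its complex conjugate. The Hessian of the squared distance of $\widetilde M$ on a pair $(\xi,\eta)$ is at least $2|\xi-\eta|^2$, where the vectors are compared by parallel transport. So its Levi form on $W$ dominates a multiple of $|\xi-\eta|^2+|\xi+\eta|^2$. It is an exhaustion, and $W$ is a Stein manifold of dimension $2n$, homotopy equivalent to $M$.

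The function $\phi=d(u(x),u(y))$ is also a psh exhaustion of $W$. Since $u$ is an isomorphism on fundamental groups, the zero set of $\phi$ is the fiber product $M\times_VM$. The sets $\{\phi<\epsilon\}$ are Runge, so $H^{2n+1}(W,\{\phi<\epsilon\};\mathbb F_2)=0$ by \cite{AN}. In the limit, $H^{2n}(M\times_VM;\mathbb F_2)$ is a quotient of $H^{2n}(W;\mathbb F_2)=\mathbb F_2$.

Let $\mathcal A=Ru_*\mathbb F_2$. Its Verdier dual is $\mathcal A[2n]$, so
$$H^{2n}(M\times_VM;\mathbb F_2)^*=H^{2n}(V,\mathcal A\otimes\mathcal A)^*=\operatorname{Hom}(\mathcal A,\mathcal A).$$
Since $u$ has degree one, the constant sheaf is a direct summand of $\mathcal A$. The endomorphism ring has dimension at most one, so there is no other summand. This is the first assertion.

On $U$ the map $u$ is real analytic. A compact real analytic set has a nonzero mod $2$ fundamental class \cite{BoH}, so the fibers in $U$ are points.
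\end{proof}

It follows that each $\Omega$ is connected, and that for singular $p$ the rank $r$ of $v$ is at least $\frac12\dim C_p$. By Lemma \ref{cone}, $\Sigma$ has measure zero and \emph{the preimages of the deep strata are thin}.

\subsection{Complex subspaces}

On the universal cover $\widetilde U$, the composition of $u$ with the developing map is the real part of a holomorphic map $F\colon\widetilde U\to E\otimes\C$. Its differential is bounded and equivariant under the holonomy. For $f\in E^*$ or $P\subset E^*$, let $F_f$ and $F_P$ denote the corresponding components.

The map $\Re F$ is a local homeomorphism. At each point $x$ of a dense open set its differential is invertible, and transports the complex structure of $M$ to a complex structure $J_x$ on $E$ and on $E^*$. Our goal is to show that $J_x$ is constant.

Call $P\subset E^*$ \emph{complex} if it is invariant under all $J_x$. The generic complex rank of $F_P$ is at least $\frac12\dim P$, with equality exactly when $P$ is complex. Let $P_0$ be the complex subspace of those $f$ for which $J_xf$ is constant. If $N$ is a complex plane (of real dimension two), then $F_N$ locally parametrizes a curve, whose tangent line determines $J_x|N$ and is determined by it. Call $N$ \emph{curved} if $J_x|N$ is not constant.

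\begin{Lemma}
There are finitely many curved planes $N_1,\dots,N_k$, and the sum $P_0\oplus N_1\oplus\dots\oplus N_k$ is direct.
\end{Lemma}

\begin{proof}
Suppose that such a sum is direct and meets a curved plane $N$ nontrivially. The intersection is complex, so the sum contains $N$. The projections of $N$ to the summands commute with all $J_x$, so each is zero or injective. The one to $P_0$ is zero. If those to $N_1$ and $N_2$ were both injective, then $J_x|N_1$ would determine $J_x|N_2$, and $F_{N_1\oplus N_2}$ would have rank one. So $N$ is one of the summands.
\end{proof}

\begin{Lemma}\label{ridge}
Suppose that $N\in\cN$ is not complex. Then the preimage of the corresponding ridge is thin, and there is a complex $(n-1)$--manifold $Y\subset E\otimes\C$ on which the elements of $N$ are constant, with the following property. If $P$ is complex and $N\not\subset P$, then $N\cap P=0$, and the $P$--coordinates map a neighborhood of a generic point of $Y$ onto an open piece of the image of $F_P$.
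\end{Lemma}

\begin{proof}
Here $v$ has rank $r=2$, so $Z$ is thin. Let $f_1,f_2$ be a basis of $N$. The form $dF_{f_1}\wedge dF_{f_2}$ is single valued and bounded on $\Omega-Z$, so it extends holomorphically. It vanishes on $Z$ by Lemma \ref{cone}(c), since $C_p$ contains no flat plane.

Now $u'(Z)$ is open in $\R^{2n-2}$. So $Z$ meets some hypersurface component $D$ of the zero set of this form in positive measure, with $u'|D$ generically of full rank. By Lemma \ref{cone}(a), applied on $D$, we have $D\subset Z$. Near a generic point, $Z=D=\{z=0\}$ for a coordinate $z$. On the sector $|\arg z|<1$ the map $F$ is Lipschitz, so it has a holomorphic limit on $D$. Let $Y=F(D)$. Its real part is open in the developed ridge.

Let $\dim P=2l$. If $F_P|D$ has rank less than $l$, then the ridge projects to dimension at most $2l-2$ in the $P$--coordinates, and $N\subset P$. Otherwise some $l$ components $y$ of $F_P$ are independent on $D$, and therefore on the nearby slices $z=\text{const}$. Since $F_P$ has rank $l$, it is a function of $y$ alone on the sector. So $D$ and the sector have locally the same image under $F_P$. The real part of this image has interior, and hence $N\cap P=0$.
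\end{proof}

\subsection{The splitting into planes}

\begin{Prop}\label{split}
$E^*=P_0\oplus N_1\oplus\dots\oplus N_k$.
\end{Prop}

Suppose not. Choose a maximal proper complex subspace $E'\subset E^*$ which contains this sum and is invariant under the holonomy. Let $L\subset E$ be its annihilator, of dimension $2m$. Let $U^\circ\subset U$ be the complement of the analytic set where $F$ or $F_{E'}$ drops rank. On $U^\circ$ the fibers of $F_{E'}$ form a foliation of complex dimension $m$, and $F$ immerses each leaf in a translate of $L\otimes\C$. Let $\tau$ be the $(n-m)$--th power of the pullback of the Euclidean K\"ahler form by $F_{E'}$. It is a bounded closed transverse volume form. (On a first reading one may take $E'=0$, so that there is a single leaf and $\tau=1$.)

Call a singular stratum $S$ \emph{transverse} if $N_S\cap E'=0$. The other singular strata form a closed set.

\begin{Lemma}\label{pp}
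The preimage of the transverse strata is locally pluripolar.
\end{Lemma}

\begin{proof}
We work in the open set $M'$ of points which are mapped to regular or transverse strata. No ridge there has a complex conormal plane, so $\Sigma\cap M'$ is thin.

Let $U'\subset M'$ be the set of points near which the local holonomy is trivial. The flat bundle and the bounded form $dF$ extend over $U'$. Suppose that a Hartogs figure lies in $U'$ and its polydisc lies in $M'$. Then a branch of $dF$ extends to the polydisc, so the holonomy is trivial there. Thus $U'$ is locally pseudoconvex.

We use the theorem of Sadullaev \cite{Sad}, in the form \cite[Lemma 5]{CS}: if a bounded closed subset of $\Delta^{n-1}\times\C$ has pseudoconvex complement and almost all its vertical slices are polar, then it is pluripolar. Each point of a closed thin set is the center of a polydisc whose side $\overline\Delta{}^{n-1}\times\partial\Delta$ misses the set. So the theorem shows that $M'-U'$ is locally pluripolar.

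Near a point of $U'$, fix a holomorphic branch of $F$. For each non-complex $N\in\cN$, the set where $F_N$ has rank less than two is a proper analytic set. It suffices to show that if $x\in U'$ lies in none of these sets, then $p=u(x)$ is regular.

The map $\Phi(t,\xi)=u(x+t\xi)/t\in T_p$ develops, off a thin set, to the real analytic map $\Re(F(x+t\xi)-F(x))/t$. So $\Phi$ is Lipschitz up to $t=0$. Suppose that $\Phi(0,\xi_0)$ lies in a singular stratum $S$. Near $(0,\xi_0)$, the distance from $\Phi$ to $S$ is the norm of the $N_S$--component of the developed map. Since $N_S$ contains a non-complex $N\in\cN$, the vector $\xi_0$ lies in the kernel of $\Re dF_N(x)$, which has real codimension two. A generic real plane meets these countably many kernels only at $0$. By Lemma \ref{cone}(c), $\Phi(0,\cdot)$ maps it to a flat plane which is regular away from the vertex. So $p$ is regular by Lemma \ref{flat}(c).
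\end{proof}

Let $\cP\to U^\circ$ be the $\mathbb P^{m-1}$--bundle of pairs $(x,[f])$, where $f\in L^*\otimes\C$ and $x$ is a critical point of $f\circ F$ on its leaf. Call a current on $\cP$ \emph{admissible of degree $j$} if it is the product of $\tau$ with $j$ closed positive $(1,1)$--currents having continuous local potentials, in the sense of \cite{BT}. Those of degree $2m-1$ are measures. They do not charge pluripolar sets. By Fubini's theorem, they do not charge the zero set of a nontrivial real analytic function which is constant on the leaves.

\begin{Lemma}\label{cut}
Let $T$ be admissible of degree $2m-2$, with $\int\omega\wedge T<\infty$, and let $\nu$ be an admissible measure. There are smooth functions $\chi_j\colon U^\circ\to[0,1]$ with compact support such that $\chi_j\to1$ almost everywhere for $\nu$, and $\int d\chi_j\wedge d^c\chi_j\wedge T\to0$.
\end{Lemma}

\begin{proof}
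Only derivatives along the leaves contribute to the integral. Near a point of a non-transverse stratum $S$, let $s$ be the squared norm of the $(N_S\cap E')$--component of the position vector. This function is constant on the leaves and tends to zero at $S$. Let $b$ be a bump function on $M$, and let $\kappa$ be a bump function equal to $1$ near $0$. Then $1-b\,\kappa(s/\epsilon)$ vanishes near the part of $u^{-1}(S)$ interior to $\{b=1\}$. As $\epsilon\to0$, it tends to $1$ almost everywhere and its energy tends to zero, by dominated convergence. We treat the strata in order of increasing dimension, using finitely many such factors at each step. The product $\chi'$ vanishes near all non-transverse strata, is close to $1$ in measure, and has energy less than any given $\delta$.

The set $K=\operatorname{supp}\chi'-U^\circ$ is compact. It is locally pluripolar by Lemma \ref{pp}, so some $\omega$--psh function $\psi_0<0$ on $M$ equals $-\infty$ on $K$ \cite{GZ}. By \cite{BK} there is a smooth $\omega$--psh function $\psi_j$ with $\psi_0\le\psi_j\le0$, and $\psi_j<-j$ on $K$. Put $\chi''=\theta(\psi_j/j)$, where $\theta$ is smooth and convex, vanishes on $(-\infty,-1]$, and has $\theta(0)=1$. Then $dd^c\chi''\ge-C\omega/j$, and $\chi''\to1$ off a pluripolar set. Integration by parts shows that $I=\int\chi'^2d\chi''\wedge d^c\chi''\wedge T$ satisfies $I\le C'/j+2\sqrt{\delta I}$. So a suitable sequence of products $\chi'\chi''$ has the required properties.
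\end{proof}

The map $\pi(x,[f])=[f]$ to $\mathbb P^{2m-1}$ is defined up to holonomy. So the Fubini--Study form pulls back to a form $T_1$ on $\cP$.

\begin{Lemma}\label{MA}
The measures $T_1^a\wedge\omega^{2m-1-a}\wedge\tau$ are finite, and $T_1^{2m-1}\wedge\tau=0$.
\end{Lemma}

\begin{proof}
On $U$ write $h=h_L+h'$, according to the orthogonal decomposition $E=L\oplus L^\perp$. For $t>0$, the function $\log\det(h_L+th')$ is psh on $U$. It is also psh near a ridge with complex conormal plane. Indeed, $L$ is tangent to such a ridge, and Lemma \ref{cone}(a) applies after rescaling the complementary factor. The rest of $\Sigma$ is closed and thin, so the function is psh in every chart of $M$. Let $G$ be the coefficient of the highest power $t^{n-m}$ in the determinant. Then $dd^c\log G$ is a closed positive current on $M$, smooth on $U^\circ$. Its powers have finite mass on $U^\circ$, since non-pluripolar products on a compact K\"ahler manifold have finite mass \cite{BEGZ}.

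Along the leaves, $dd^c\log G$ is the pullback of the K\"ahler form of the Grassmannian by the Gauss map of $F$. The bundle $\cP$ is the pullback of a flag manifold by the same map. So the fiber integrals of the powers of $T_1$ are dominated, along the leaves, by multiples of powers of $dd^c\log G$. This proves finiteness.

Now consider the Lie norm on $L^*\otimes\C$,
$$\|f\|^2=|f|^2+\sqrt{|f|^4-|f\cdot f|^2}.$$
It is a complex norm, invariant under the orthogonal group. So $\psi=\log(\|f\|^2/|f|^2)$ is Lipschitz on $\mathbb P^{2m-1}$, and $T_2=T_1+dd^c\psi$ is a closed positive current on $\cP$. The function $\psi$ is smooth off $\mathbb{RP}^{2m-1}$. On a complexified real plane, with isotropic coordinates $a,b$, the norm is proportional to $\max(|a|,|b|)$. Hence the Levi form of $\log\|f\|$ on $\mathbb P^{2m-1}$ is degenerate off $\mathbb{RP}^{2m-1}$, and $T_2^{2m-1}\wedge\tau$ is concentrated on $\pi^{-1}(\mathbb{RP}^{2m-1})$.

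Let $T=T_1^a\wedge T_2^b\wedge\omega^c\wedge\tau$, with $a+b+c=2m-2$, and suppose that $T_1\wedge T$ and $\omega\wedge T$ have finite mass. We have $d\psi\wedge d^c\psi\le CT_1$, so Lemma \ref{cut} and the Cauchy--Schwarz inequality give
$$\int\chi_j^2\,(T_2-T_1)\wedge T=-2\int\chi_j\,d\chi_j\wedge d^c\psi\wedge T\longrightarrow0.$$
Thus $T_2\wedge T$ and $T_1\wedge T$ have the same finite mass. By induction on $b$,
$$\int T_1^{2m-1}\wedge\tau=\int T_2^{2m-1}\wedge\tau.$$

The form $T_1^{2m-1}\wedge\tau$ is nonzero at $(x,[f])$ exactly when $x$ is a nondegenerate critical point of $f\circ F$ on its leaf. This cannot happen for real $f$. For $u$ maps the leaf homeomorphically into a translate of $L$, so the level sets of $\Re f\circ F$ are topological manifolds. At a nondegenerate critical point the level set would be a cone over $S^{m-1}\times S^{m-1}$. Therefore, if $T_1^{2m-1}\wedge\tau$ were not identically zero, $\pi^{-1}(\mathbb{RP}^{2m-1})$ would lie in a proper analytic set. The right hand integral would then vanish, a contradiction.
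\end{proof}

\begin{Lemma}\label{cyl}
$J_x|L$ is constant.
\end{Lemma}

\begin{proof}
By Lemma \ref{MA}, the locally defined map $\Pi=(F_{E'},\pi)$ on $\cP$ has generic rank $n-m+\rho$, with $\rho<2m-1$. Its generic fibers have dimension $l=2m-1-\rho>0$.

We recall why they are linear. Over a fixed leaf, $\langle f,dF\rangle=0$, and so $d\langle f,F\rangle=\langle df,F\rangle$. Hence $\langle f,F\rangle$ is locally a function on the cone swept out by $f$, and its differential prescribes the pairing of $F$ with the tangent space of this cone. These are $\rho+1$ linear conditions. So $F$ maps a generic fiber locally biholomorphically onto an open subset of an affine $l$--plane. Let $\Lambda\subset L\otimes\C$ be its direction. We claim that $\Lambda$ is constant.

Regard $dF$ modulo $\Lambda$ as a linear map on the tangent space to the image of $\Pi$. In orthonormal affine coordinates $w$ on a fiber, it has the form $A+Bw$, where $B$ is the derivative of $\Lambda$. If $\Lambda$ is not constant, then $B\ne0$ on almost every fiber. The function
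$$\phi=\bigl(1+|A+Bw|^2/|B|^2\bigr)^{1/2}$$
is well defined almost everywhere on $\cP$. For the flat metric of the fibers it satisfies $|\nabla\phi|\le1$ and $\Delta\phi>0$.

The measure $\nu=\omega_u^l\wedge T_1^\rho\wedge\tau$ is nonzero, and finite by Lemma \ref{MA}. By the coarea formula it is locally an integral of the flat volumes of the fibers. Almost every fiber misses the set where $\Pi$ drops rank, since the image of that set has smaller dimension. So we may integrate by parts on the fibers. With the functions of Lemma \ref{cut} for $T=\omega_u^{l-1}\wedge T_1^\rho\wedge\tau$, we get
$$\int\chi_j\Delta\phi\,d\nu\le\int|\nabla\chi_j|\,d\nu\longrightarrow0.$$
This contradiction proves the claim.

Thus the intersection $\Lambda_0$ of the images under $dF$ of all tangent spaces to the leaves is nonzero. The subspace $\Re\Lambda_0\subset L$ is invariant under the holonomy, and each $J_x$ acts on it by $\Re\lambda\mapsto\Re i\lambda$. Its annihilator is a proper invariant complex subspace containing $E'$. By maximality, $\Re\Lambda_0=L$.
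\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
By Lemma \ref{flat}(a), some $N\in\cN$ is not contained in $E'$. It is not complex, so $N\cap E'=0$ by Lemma \ref{ridge}. Take $0\ne f\in N$. By Lemma \ref{cyl} there is an $f'\in E^*$ with $J_xf\equiv f'$ modulo $E'$ for all $x$. The complex subspace $E'+\langle f,f'\rangle$ meets $N$, so it contains $N$, and we may take $f'\in N$. For one choice of sign, $F_{f'}\pm iF_f$ is constant on the leaves. So it is locally a function of $F_{E'}$. It is constant on $Y$, which projects onto an open piece of the image of $F_{E'}$. Hence it is constant, and $N$ is complex. This is a contradiction.
\end{proof}

\begin{Prop}\label{dich}
Either $E^*=P_0$ and every $N\in\cN$ is complex, or $E^*=N_1\oplus\dots\oplus N_n$. In the second case each $N\in\cN$ either is some $N_i$, or lies in some $N_i\oplus N_j$ and defines a real affine isomorphism between pieces of the curves parametrized by $F_{N_i}$ and $F_{N_j}$.
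\end{Prop}

\begin{proof}
Let $N\in\cN$ be non-complex, and take $0\ne f\in N$. The nonzero components of $f$ generate complex planes $P_1,\dots,P_l$, of which at most one lies in $P_0$. By Lemma \ref{ridge}, their sum contains $N$, so that $l\ge2$, and no proper subsum meets $N$. Hence $N$ projects isomorphically to each $P_s$.

The projection of $Y$ is a hypersurface in the product of the corresponding curves $\varphi_s(z_s)$, and it dominates each proper subproduct. On it $\sum A_s\varphi_s(z_s)$ is constant, for invertible real matrices $A_s$. So the vectors $A_s\varphi_s'(z_s)$ are parallel there. If $l\ge3$, any two of the $z_s$ vary independently, and all the curves would be lines. So $l=2$, and the two curves are affinely equivalent. In particular both planes are curved.

Thus every $N\in\cN$ lies in $P_0$ or in $\bigoplus N_i$. If both spaces were nonzero, a plane spanned by one vector from each annihilator would contradict Lemma \ref{flat}(a).
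\end{proof}

\subsection{Exclusion of the curved planes}

\begin{Prop}\label{curved}
The second case of Proposition \ref{dich} does not occur.
\end{Prop}

Suppose that it does. Write $E=\bigoplus E_i$ for the dual decomposition, and put $F=(F_i)$ and $u_i=\Re F_i$. The holonomy permutes the indices, so symmetric expressions in them are well defined on $U$. A ridge with conormal plane $N_i$ is \emph{of type $i$}. The others are \emph{diagonal}.

Since $F_i$ has rank one, it is locally a holomorphic function of a single holomorphic function $z_i$ \cite{MM}. Since $u$ is injective on $U$, the $z_i$ are coordinates, and each $z_i\mapsto u_i$ is an injective harmonic map. It is a diffeomorphism by Lewy's theorem. So $J_x=\bigoplus\mu_i$, where $\mu_i$ is locally a nonconstant real analytic function of $u_i$. It takes values in the hyperbolic plane $H_i$ of oriented complex structures on $E_i$, and is holomorphic in $z_i$. Once a center is chosen, we identify $H_i$ with the unit disc. For the moment we take as center the structure given by the metric on $N_i$.

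\medskip
\noindent\emph{Local models.} Near a ridge of type $i$, $\mu_i$ is a conformal structure on the punctured normal cone. If the vertex is a conformal puncture, then $|\mu_i|$ extends over it as a continuous subharmonic function less than $1$.

Otherwise the vertex corresponds to a boundary circle, and we call the ridge a \emph{slit} (compare Example \ref{slit}). Then $u_i$ is constant on the circle, so $F_i$ extends across it by reflection. The extension of $\mu_i$ maps the circle to $\partial H_i$ and the inside to $H_i$, so it has no critical point on the circle. Hence, for any center invariant under the holonomy, $\zeta_i=\log\mu_i$ is a coordinate on the universal cover of a \emph{collar} $-\epsilon<\Re\zeta_i\le0$. We have
\begin{equation}\label{b}
q_i:=dF_i\cdot dF_i=b_i(\zeta_i)\,d\zeta_i^2,
\end{equation}
where the product is taken with the metric of $N_i$. The function $b_i$ is holomorphic and periodic in $\Im\zeta_i$. On $\Re\zeta_i=0$ the vector $dF_i/d\zeta_i$ is real, so $b_i\ge0$ there. Thus \emph{the mean of $b_i$ over a period is a positive constant}.

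\begin{Lemma}\label{model}
Near any $p\in V$, each $\mu_i$ is either a real analytic function of $u_i$ on a full disc, or is the same function of $u_i$ as near a ridge of type $i$ whose closure contains $p$. Every holonomy orbit of indices contains the type of a slit.
\end{Lemma}

\begin{proof}
Work in the neighborhood $\max|u_j|<\delta$ of the vertex of $T_p$. Take a polygonal path in the disc $|u_i|<\delta$, avoiding $0$ if there is a ridge of type $i$. It lifts to the regular set if the other coordinates are held fixed at generic values. So $\mu_i$ continues along every such path. The regular part of the neighborhood is connected, and the first assertion follows.

Consequently the unordered tuple $(|\mu_i|)$ extends continuously to $V$, and an entry equals $1$ exactly on the closures of the slits. If an orbit of indices had no slit, the largest of the corresponding $|\mu_i|$ would attain its maximum. In a local model this contradicts the maximum principle.
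\end{proof}

\begin{Lemma}\label{center}
The centers can be chosen so that they are preserved by the holonomy and by the isomorphisms $E_j\to E_i$ coming from diagonal ridges.
\end{Lemma}

\begin{proof}
Let $\mathcal G_i$ be the set of germs obtained from $u_i\mapsto\mu_i$ by analytic continuation in the plane $E_i$. These sets correspond to one another under the holonomy and, by Proposition \ref{dich}, under the diagonal isomorphisms. Generic polygonal paths lift to $\widetilde U$, so every germ in $\mathcal G_i$ occurs on $\widetilde U$ after a small shift of its base point.

Let $K_i\subset H_i$ be the set of values of those germs which have no inverse continuing analytically to the hyperbolic disc of radius one about the value. Germs with values near $\partial H_i$ lie deep in a collar, so $K_i$ is bounded.

Suppose that $K_i$ is empty. The inverse of a germ is a harmonic map $\Re F_i$ of the variable $\mu_i$. It is a local diffeomorphism except at the isolated zeros of $F_i'$, so its local inverses again belong to $\mathcal G_i$. Hence the inverse of a collar germ continues to all of $H_i$. It has constant boundary values, which is absurd.

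So $K_i$ is nonempty, and we take its circumcenter.
\end{proof}

From now on we use these centers, and put $m_i=|\mu_i|$. On a diagonal ridge, $\mu_i/\mu_j$ is a constant of modulus one. Fix $t_0<1$ so large that the sets $m_i\ge t_0$ lie in collars, and that $m_i<t_0$ on each ridge of type $i$ which is not a slit. Choose $t_0<t_1<\dots<t_{n+1}<1$. The open sets
$$O_a=\{x\in M:\ m_i(x)\ne t_a\text{ for all }i\},\qquad1\le a\le n+1,$$
cover $M$. On $O_a\cap O_b\cap U$, for $a<b$, put
$$\xi_{ab}=\sum_{t_a<m_i<t_b}\frac{\partial}{\partial\zeta_i}.$$
Let $\Sigma_*$ be the preimage of the diagonal ridges and the deep strata. It is closed and thin.

\begin{Lemma}\label{ext}
Near the preimage of a ridge of type $i$, the maps $F_j$ and $\mu_j$ with $j\ne i$ extend holomorphically. The differential $Q=\sum q_i$ extends holomorphically to $M$, and $\xi_{ab}$ extends holomorphically to $O_a\cap O_b$.
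\end{Lemma}

\begin{proof}
Near a ridge of type $i$, $q_i$ is holomorphic by Lemma \ref{cone}(b). It is not identically zero, since $N_i$ is curved. So its kernel is a meromorphic field of hyperplanes. For $f\in N_j$, let $f'$ be the component of $f$ orthogonal to $N_i$. Then $F_{f'}$ is holomorphic on $\Omega$, and $dF_f=dF_{f'}$ on the kernel of $q_i$. Taking ratios shows that $\mu_j$ is meromorphic on $\Omega$. So is $dF_f$, which is the multiple of $d\mu_j$ agreeing with $dF_{f'}$ on that kernel. Both are bounded, hence holomorphic. Thus $Q$ is holomorphic and $\xi_{ab}$ is meromorphic off $\Sigma_*$. Since $Q$ is bounded, it remains to show that $\xi_{ab}$ is locally bounded.

The complex flow of $\xi_{ab}$ adds the time to those $\zeta_i$ which occur in the sum, and fixes the other $u_j$. For starting points in a compact subset of $O_a\cap O_b$, this formula makes sense on a disc of times of fixed radius, during which no $m_i$ crosses $t_a$ or $t_b$. We claim that for almost every starting point the resulting disc stays in $V_{\rm reg}$.

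Generically it misses the deep strata, which have codimension at least three. It cannot reach a ridge of type $i$ with $i$ in the sum, by the choice of $t_0$. It cannot reach a diagonal ridge with just one index in the sum, since $m_i=m_j$ there. Every other ridge is given by one of countably many equations which the flow preserves. This proves the claim.

So at almost every point, $\xi_{ab}$ is the derivative of a holomorphic disc of fixed radius in $M$. It is bounded by the Ahlfors--Schwarz lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{curved}]
The $\xi_{ab}$ form a \v Cech cocycle. Since $H^1(M,T_M)=0$, we have $\xi_{ab}=\eta_a-\eta_b$, with $\eta_a$ holomorphic on $O_a$. Let $\theta$ be a smooth nondecreasing function which is $0$ near $[0,t_0]$ and $1$ near $1$. The forms
$$\lambda=\sum_i\bigl(\theta(m_i)-1_{\{m_i>t_a\}}\bigr)\,b_i\,d\zeta_i+Q(\eta_a,\cdot)\qquad\text{on }O_a$$
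agree on the overlaps. By Lemma \ref{ext}, $\lambda$ is smooth off $\Sigma_*$, and $\lambda$ and $d\lambda$ are bounded. Since $\Sigma_*$ has zero $(2n-1)$--measure, Stokes' theorem gives $\int d\lambda\wedge\omega^{n-1}=0$. That is,
$$\int_M\sum_im_i\theta'(m_i)\,b_i\,|d\zeta_i|^2\,\omega^n=0.$$

Write $b_i=c_i+\partial k_i/\partial\Im\zeta_i$, where $c_i>0$ is the mean found after \eqref{b}, and $k_i$ is periodic with mean zero. Stokes' theorem for $\sum k_i\,d\theta(m_i)$ shows that the second term contributes nothing to the integral. The first term contributes a positive amount, since slits exist. This is a contradiction.
\end{proof}

\subsection{Proof of the Rigidity Theorem}

By Propositions \ref{dich} and \ref{curved}, $J_x=J$ is constant and every $N\in\cN$ is $J$--invariant. So $J$ is a parallel complex structure on $V_{\rm reg}$, and $u\colon U\to V_{\rm reg}$ is biholomorphic. All strata are complex by Lemma \ref{flat}(b).

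Split each $T_p$ orthogonally for $g_J$, and write $u=(u',v)$ accordingly. We show by induction on the codimension of the stratum that $Z$ is analytic. By the inductive hypothesis, $\Sigma-Z$ is thin in $\Omega$. The function $\log|v|$ is psh on $\Omega\cap U$, continuous off $Z$, and tends to $-\infty$ on $Z$. So it is psh on $\Omega$. Since $v$ is Lipschitz, its Lelong number is at least one on $Z$, and it is zero elsewhere. Hence $Z$ is analytic by Siu's theorem on Lelong numbers \cite{S1}.

It follows that $u'$ is holomorphic. So each fiber of $u$ is a compact connected analytic subset of the Stein manifold $\widetilde M$, and hence is a point. Thus $u$ is a homeomorphism, and the preimage of a stratum of real dimension $2k$ has pure complex dimension $k$. By the Remmert--Stein theorem, $\Sigma$ is a hypersurface.

Along a ridge, $u'$ and $z=v^{1/\beta}$ are holomorphic coordinates, and the volume form of $g_J$ is a constant multiple of $|z|^{2\beta-2}$ times the standard one. On $U$ the metric is flat. The Poincar\'e--Lelong formula now gives (2).

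Finally, suppose that $g_J\ne g$. Then $g(J\cdot,J\cdot)$ is not proportional to $g$, and its eigenspaces give a nontrivial orthogonal splitting $E=E^+\oplus E^-$ invariant under the holonomy. If no cone angle is a multiple of $\pi$, the rotation about each ridge acts irreducibly on its normal plane. So each normal plane lies in $E^+$ or in $E^-$. A plane spanned by one vector from each summand then contradicts Lemma \ref{flat}(a). This completes the proof of Theorem A.\qed

\section{Linear singularities}

By \cite{dBP}, each tangent cone of the metric $g_J$ on $M$ has holomorphic coordinates in which its dilations are linear and diagonal. We say that $V$ has \emph{linear singularities} if these coordinates can be chosen so that the singular set is a union of hyperplanes $H=\{\ell_H=0\}$. In that case it is proved in \cite{dBP} that the Levi-Civita connection is
\begin{equation}\label{conn}
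\nabla=d+\sum_Ha_HP_H\frac{d\ell_H}{\ell_H}.
\end{equation}
Here $a_H=\beta_H-1>0$, and $P_H$ is a constant projection with kernel $H$. For each intersection $W$ of hyperplanes, flatness implies that $\sum_{H\supset W}a_HP_H$ commutes with each of its terms (see also \cite{CHL}).

\begin{TB}
Suppose that $M$ is complex hyperbolic and that $V$ has linear singularities. Then the $D_j$ are immersed totally geodesic hypersurfaces, and $n\le6$.
\end{TB}

\begin{proof}
Write $c_1(K_M)=(n+1)h$, where $h$ now denotes a multiple of the K\"ahler form, or its class. The normalization $D$ of $D_j$ is a smooth immersed hypersurface, and the residue of $\nabla$ gives a holomorphic projection $P$ of $T_M|D$ with kernel $T_D$.

Such a hypersurface is totally geodesic, by the following known argument (compare \cite{Mo}). The first Chern class of the normal bundle $N_D$ is represented by the trace of $P$ times the curvature form of $M$. Since the holomorphic sectional curvature is constant, this trace is $-h$. The quotient metric represents the same class by $-h$ plus the square of the second fundamental form. So the latter vanishes. Moreover $T_D\otimes N_D^{-1}$ has negative mean curvature and hence no sections. Therefore $P$ is the orthogonal projection.

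We now work in the ball. Call a nonempty intersection $W$ of singular hypersurfaces \emph{irreducible} if the hypersurfaces containing it cannot be divided into two mutually orthogonal families. For such $W$, the commutation relations show that $\sum_{H\supset W}a_HP_H$ is a scalar $A_W$ times the projection onto $W^\perp$, with
$$A_W=\frac1{\operatorname{codim}W}\sum_{H\supset W}a_H.$$
If $W\subset Z$ are both irreducible, then $A_W\ge A_Z$.

Let $Z$ be irreducible of dimension $d\ge1$. Its quotient by its stabilizer is compact, and we compute in the cohomology of that quotient. For each intersection $W$ of codimension one in $Z$, let $R_W$ be the sum of $a_HP_H$ over those $H$ which contain $W$ but not $Z$. It preserves $T_Z$ and $Z^\perp$. Let $t_W\ge0$ and $n_W$ be its traces on these spaces. If $W$ is irreducible, then $t_W=A_W$ and $n_W=(n-d)(A_W-A_Z)$. Otherwise $n_W=0$. Restricting \eqref{conn} to $Z$, and restricting the formula of Theorem A to $Z$, we get
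$$(d+1)h=\sum t_W[W],\qquad(n+1)h=\sum(t_W+n_W)[W]-(n-d)A_Z\,h.$$
Subtracting gives
\begin{equation}\label{normal}
\sum_{W\text{ irreducible}}(A_W-A_Z)[W]=(1+A_Z)\,h.
\end{equation}
In particular $Z$ contains an irreducible $W$ of dimension $d-1$.

Choose an irreducible $Z$ of dimension one with $A_Z$ as large as possible. By \eqref{normal}, with sums over irreducible points,
$$\sum A_W\le2\deg h<2\sum(A_W-A_Z).$$
So some irreducible point $W$ has $A_W>2A_Z$.

Among the hypersurfaces through $W$, let $H$ have the least weight $a$. Those which are not orthogonal to $H$ meet it in irreducible intersections $Y$ of codimension two. Each $Y$ lies on at least three hypersurfaces, so $2A_Y\ge3a$. The hypersurfaces through $Y$ other than $H$ therefore have total weight $2A_Y-a\le4(A_Y-a)$. Evaluating the sum of the residues at $W$ on the normal to $H$ gives $A_W=a+\sum_Y(A_Y-a)$. Hence $H$ and the hypersurfaces not orthogonal to it have total weight less than $4A_W$.

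The remaining hypersurfaces through $W$ have total weight greater than $(n-4)A_W$, and their normals span at most $n-1$ dimensions. Dividing them into mutually orthogonal families, we find an irreducible $Z'$ of positive dimension with
$$A_{Z'}>\frac{n-4}{n-1}A_W.$$
If $n\ge7$, then $A_{Z'}>A_W/2>A_Z$. But $Z'$ contains an irreducible intersection of dimension one, and this contradicts the choice of $Z$.
\end{proof}

\begin{Remark}
Theorem B confirms the expectation of \cite{DOZ}, for metrics with linear singularities, whenever $n\ge7$ or $M$ has no closed totally geodesic complex hypersurface. Polyhedral K\"ahler cones can also be singular along tangent or cuspidal curves, such as $x^p=y^q$ \cite{P1}. The projection $P$ can have poles at such points, and the proof of Theorem B does not apply. By Theorem A, any nonpositively curved piecewise Euclidean metric on one of these manifolds would have to have nonlinear complex singularities.
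\end{Remark}

\end{document}
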